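\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\slack}{\mathrm{slack}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}

\title{The Cost of Exact Dominant-Strategy Truthfulness\\ in Multi-Item Auctions Is Doubly Exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller offers $m$ items to $n$ independent additive bidders, using an auction in which no bidder gains more than $\eps$ by lying. How small must $\eps$ be for an exactly truthful auction to earn the same revenue, up to $\delta$? For Bayesian incentives, it has long been known that $\eps=1/\poly(n,m,1/\delta)$ is enough. The known proofs do not apply to dominant strategies.

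We show that for dominant strategies the threshold is doubly exponential. It always suffices that $\log\log(1/\eps)\ge\poly(n,m,1/\delta)$. Conversely, $\log\log(1/\eps)\ge m^{\Omega(1)}$ is necessary, already for three bidders and $\delta=1/m$. It follows that learning an exactly truthful auction within $1/m$ of optimal, for three bidders with arbitrary independent type distributions, takes $2^{2^{m^{\Theta(1)}}}$ samples. Our starting point is the quadratic envy gap that Gagushin, Mertzanidis and Psomas used to round fair allocations.
\end{abstract}

\tableofcontents

\section{Introduction}

General methods for designing multi-item auctions often return an auction that is only approximately truthful. This happens when values are rounded to a grid, when the prior is learned from samples~\cite{GW21,BCD20}, and when the auction is a trained neural network~\cite{DFNPR19}. The seller would then like to remove the remaining incentive to lie without giving up much revenue.

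Two cases are well understood. With one bidder, a small discount on all prices converts an $\eps$-truthful auction into a truthful one, at a loss of order $\sqrt\eps$~\cite{BBHM05}. With many bidders and \emph{Bayesian} incentive compatibility (BIC), the reductions of~\cite{DW12,RW15} lose $O(n\sqrt{m\eps})$. Both arguments let a bidder choose again from a fixed list of options.

Under \emph{dominant-strategy} incentive compatibility (DSIC), each bidder's options depend on the other bids. If two bidders choose again, they may claim the same item, and the rule that resolves the conflict may itself be manipulable. The learning theorems of Gonczarowski and Weinberg~\cite{GW21} reflect this obstacle. They give exact truthfulness for one bidder, or for one parameter per bidder, but only approximate DSIC in general.

This paper determines, up to the polynomial in the top exponent, how accurate an auction must be before it can be made exactly DSIC. It does the same for the number of samples needed to learn an exactly DSIC auction.

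\subsection{Our Contributions}

Values lie in $[0,1]$. Different bidders are independent, while one bidder's values for different items may be correlated. Our two main results are the following.
\begin{itemize}
\item For $\eps=2^{-2^{O(n^2m^3/\delta^2)}}$, every $\eps$-DSIC auction can be converted into a DSIC auction that loses at most $\delta$ in revenue (\Cref{cor:upper}).
\item For $\eps=2^{-2^{m^{\Omega(1)}}}$, there is an instance with three bidders in which an $\eps$-DSIC auction earns more than $1/m$ above every DSIC auction (\Cref{thm:lower}).
\end{itemize}
The second result compares optimal revenues. It therefore applies to every transformation, even one that knows the prior and has unlimited running time. In particular, the loss cannot be bounded by $\poly(n,m)/\log^{c}(1/\eps)$ for any $c>0$.

\paragraph{Learning from samples.}
A learner that may output a $\delta$-DSIC auction needs only $n^2(m/\delta)^{O(m)}$ samples to come within $\delta$ of the optimal DSIC revenue. Exponential dependence on $m$ is known to be necessary even for one bidder~\cite{DHN14}. We prove that exact DSIC costs a second exponential: $2^{2^{\poly(n,m,1/\delta)}}$ samples suffice, and $2^{2^{m^{\Omega(1)}}}$ are needed for $n=3$ and $\delta=1/m$ (\Cref{thm:learn}).

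\subsubsection*{Our Techniques}

Gagushin, Mertzanidis and Psomas~\cite{GMP25} study envy-free allocations without money. Their \textsc{Relative Norm} mechanism gives each agent a share that is affine in her normalized values. She then prefers her own bundle to another agent's by a margin proportional to the \emph{squared distance} between their valuations, and this margin pays for rounding errors. We apply the idea to the possible types of a single bidder, since truthfulness says that no type envies another. If types are at distance $R$, a margin of order $R^2$ removes any much smaller incentive to lie.

General priors have arbitrarily close types, so we need the \emph{error} to be quadratic in the distance too. We smooth the auction at a sequence of scales. At each scale, we shift the bidder's values slightly, so as to cancel the allocation errors of the coarser scales. The shift varies slowly, so the incentive it creates is quadratic, and the margin absorbs it. Each scale must be a fixed power of the previous one, which produces the double exponential.

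The lower bound shows that this repeated powering is unavoidable. It rests on a converse to the quadratic margin: along a row of types with spacing $R$, a truthful auction has an average margin of only $O(R^2)$ between neighbors. Thus its behavior at scale $R$ constrains its behavior almost down to scale $R^2$. We build an instance in which revenue forces certain items to be allocated whenever two bidders' types agree on a short string. Rows carry this obligation to finer scales, and an error-correcting code transfers it to longer strings. After $L$ rounds, the strings occupy doubly exponentially small digits. An approximately truthful auction can still react to those digits. An exactly truthful one must also allocate the items when the strings are absent, which is wasteful.

\paragraph{Future Directions.}
The polynomials in our two bounds are far apart. Our lower bound uses three bidders, a growing number of items, and correlation among each bidder's values. We do not determine the threshold for two bidders, for a fixed number of items, or for independent item values.

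\subsection{Related Work}

\paragraph{From approximate to exact incentives.}
The $\eps$-BIC to BIC reductions for revenue are due to Daskalakis and Weinberg~\cite{DW12} and Rubinstein and Weinberg~\cite{RW15}. Cai et al.~\cite{COVZ21} give an efficient version, and Conitzer et al.~\cite{CFPS21} give one that preserves welfare. For a single buyer, Hart and Nisan~\cite{HN25} prove continuity of the optimal revenue in the Wasserstein distance. We know of no published counterpart for DSIC auctions with several multi-dimensional bidders and arbitrary priors.

Closest to our upper bound, besides~\cite{GMP25}, is the work of Nissim, Smorodinsky and Tennenholtz~\cite{NST12}. They mix an approximately truthful mechanism with a strictly truthful one on a discrete type space. Fiat et al.~\cite{FKKV13} study quadratic incentive margins and their connection to proper scoring rules. \Cref{lem:gap} is an instance of these ideas. We also use distribution-preserving surrogates, as in Hartline and Lucier~\cite{HL10}, and Blackwell's approachability argument~\cite{Bla56}.

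\paragraph{Sample complexity and duality.}
Polynomially many samples suffice to learn approximately truthful auctions under independent values~\cite{GW21}, and under graphical models of bounded complexity~\cite{BCD20}. For arbitrary type distributions, Dughmi, Han and Nisan~\cite{DHN14} prove a singly exponential lower bound. Our revenue calculation uses the flows and virtual values of Cai, Devanur and Weinberg~\cite{CDW16}. The strings in our construction are compared by standard Reed--Solomon fingerprints~\cite{RS60}, and their labels use the classical fact that a parabola is a Sidon set.

\section{Preliminaries}\label{sec:prelim}

Bidder $i\in[n]$ has a type $v_i\in[0,1]^m$. A \emph{prior} is a product $D=D_1\times\dots\times D_n$ of type distributions. We write $e_j$ for the $j$-th unit vector.

\paragraph{Mechanisms.}
A mechanism $\M=(x,p)$ is a measurable map defined on a product of type sets. It gives item $j$ to bidder $i$ with probability $x_{ij}(v)$, where $\sum_i x_{ij}(v)\le1$, and charges her $p_i(v)\ge0$. Her utility is $v_i\cdot x_i(v)-p_i(v)$. The expected total payment under truthful bidding is $\Rev(\M,D)$. Given $v_{-i}$, the \emph{menu} of bidder $i$ consists of the allocation--payment pairs she can obtain by bidding, together with the null option $(0,0)$.

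\paragraph{Incentives.}
A mechanism is \emph{$\eps$-truthful} if, at every profile, each bidder's utility is within $\eps$ of her utility for the best option on her menu. It is \emph{individually rational} (IR) if all utilities are nonnegative. We say \emph{truthful} for $0$-truthful, that is, DSIC and IR. As usual, utilities are expectations over the mechanism's coins. We write $\OPT(D)$ for the supremum revenue of truthful mechanisms defined on all of $[0,1]^{nm}$.

We need two routine facts, proved in \Cref{app:prelim}. The exact version of the first is noted by Lundy and Fu~\cite{LF20}.

\begin{lemma}\label{lem:extend}
An $\eps$-truthful mechanism on a finite domain extends to an $\eps$-truthful mechanism on $[0,1]^{nm}$ with finite menus.
\end{lemma}

\begin{lemma}\label{lem:round}
Let $\M$ be $\eps$-truthful on a domain of $D$-probability one. Let $\tilde D$ result from rounding all values down to multiples of $\gamma$. Averaging $\M$ over each rounding cell gives an $(\eps+m\gamma)$-truthful mechanism on the support of $\tilde D$, with revenue $\Rev(\M,D)$.
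\end{lemma}

\section{Conditions Under Which Exact Truthfulness Is Cheap}\label{sec:upper}

We begin with the counterpart of the \textsc{Relative Norm} mechanism in a setting with payments. The \textsc{Quadratic} mechanism sets $x_i=v_i/n$ and $p_i=\norm{v_i}_2^2/(2n)$. It is feasible and IR.

\begin{lemma}\label{lem:gap}
Let $\M$ be $\eps$-truthful and IR on a domain in which distinct types of each bidder are at Euclidean distance at least $R$. If $\eta=2n\eps/R^2\le1$, then running \textsc{Quadratic} with probability $\eta$, and $\M$ otherwise, is truthful.
\end{lemma}
\begin{proof}
In \textsc{Quadratic}, type $v_i$ gets utility $(\norm{v_i}_2^2-\norm{v_i-v_i'}_2^2)/(2n)$ by bidding $v_i'$. In the mixture, a lie therefore gains at most $\eps-\eta R^2/(2n)=0$.
\end{proof}

The rest of this section removes the separation assumption. Fix $\delta\in(0,1)$, and let
\[
T=\lceil 4m/\delta^2\rceil,\qquad R_0=\frac{\delta^2}{150nm^2},\qquad R_k=R_{k-1}^5,\qquad \alpha_k=R_{k-1}^4 .
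\]
Let $\hat D$ be a prior with finite support. Let $\M=(x,p)$ be $\eps$-truthful on that support, with $\eps\le R_{T+1}$, and extend it by \Cref{lem:extend}. All its prices lie in $[0,2m]$.

\paragraph{Smoothing.}
Let $b(s)=1-|s|+\sin(2\pi|s|)/(2\pi)$ for $|s|\le1$, and $b(s)=0$ otherwise. This function is nonnegative and $C^2$, with $|b'|\le2$ and $|b''|\le7$. Its integer translates sum to one, so $\int b=1$.

At scale $k$, a bid $v_i$ gets a random \emph{surrogate} $w_i$ as follows. Draw $a\in\mathbb Z^m$ with probability $B_a(v_i)=\prod_j b(v_{ij}/R_k-a_j)$. Then draw $w_i$ with probability proportional to $\hat D_i(w_i)B_a(w_i)$. If all these weights vanish, take the point of $[0,1]^m$ nearest to $R_ka$. Always $\norm{w_i-v_i}_\infty\le2R_k$, and $v_i\sim\hat D_i$ implies $w_i\sim\hat D_i$. Surrogates of different bidders are independent.

Now fix $i$ and $v_{-i}$. Define the \emph{target}
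\[
Y_k(v_i)=\EE\big[(p_i(w)/(2m),\,x_i(w))\big]\in[0,1]^{m+1}.
\]
Let $\zeta$ be independent noise with density $\prod_j b(\zeta_j/R_k)/R_k$. For $z\in\R^m$, let $(g,q)$ maximize $(z+\zeta)\cdot g-q$ over the menu of $i$ at $w_{-i}$. Put
\[
u_k(z)=\EE[(z+\zeta)\cdot g-q],\qquad F_k(z)=\EE\big[(q/(2m),\,g)\big].
\]
The function $u_k$ is convex and nonnegative, and $\nabla u_k=\EE[g]$.

\paragraph{Correcting the errors.}
Start with $\lambda_1=0$, and write $\lambda_k=(\lambda_k^0,\lambda_k')\in\R\times\R^m$. For $k=1,\dots,T$, define the following functions of $v_i$:
\[
h_k=\frac{\lambda_k^0}{2m}v_i+\lambda_k',\qquad z_k=v_i-\alpha_kh_k,\qquad E_k=F_k(z_k)-Y_k,\qquad \lambda_{k+1}=\lambda_k+\frac{E_k}{T}.
\]
Note that $\norm{\lambda_k}_\infty\le1$ and $\norm{h_k}_\infty\le2$. We first show that the errors $E_k$ nearly cancel at every profile.

\begin{lemma}\label{lem:cancel}
For every profile, $\norm{\frac1T\sum_{k=1}^T E_k}_2\le\delta$.
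\end{lemma}
\begin{proof}
Fix $k$, $w$ and $\zeta$, and let $(g,q)$ be the option chosen at $z_k+\zeta$. Put $\Delta_x=g-x_i(w)$, $\Delta_p=q-p_i(w)$ and $\beta=\alpha_k\lambda_k^0/(2m)$. We can write
\[
z_k+\zeta=(1-\beta)w_i-\alpha_k\lambda_k'+\xi,\qquad \norm{\xi}_\infty\le5R_k.
\]
The choice of $(g,q)$ gives $\Delta_p\le(z_k+\zeta)\cdot\Delta_x$. Since $\M$ is $\eps$-truthful, $w_i\cdot\Delta_x\le\Delta_p+\eps$. As $0\le 1-\beta\le2$, these combine to
\[
\beta\Delta_p+\alpha_k\lambda_k'\cdot\Delta_x\le2\eps+5mR_k\le7mR_k .
\]
Taking expectations and dividing by $\alpha_k$ gives $\lambda_k\cdot E_k\le7mR_{k-1}\le\delta^2/4$. Hence
\[
\norm{\lambda_{k+1}}_2^2\le\norm{\lambda_k}_2^2+\frac{\delta^2}{2T}+\frac{m+1}{T^2}.
\]
Summing over $k$ yields $\norm{\lambda_{T+1}}_2^2\le\delta^2$.
\end{proof}

The shift at scale $k$ depends only on coarser scales, so it varies slowly. The calculation is in \Cref{app:upper}.

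\begin{lemma}\label{lem:smooth}
All first and second partial derivatives of $\alpha_kh_k$ with respect to $v_i$ are at most $R_{k-1}$ in absolute value.
\end{lemma}

We can now add the quadratic margin.

\begin{theorem}\label{thm:upper}
There is a truthful mechanism $\M'$ on $[0,1]^{nm}$ such that
\[
\Rev(\M',D)\ge\Rev(\M,\hat D)-10nm\delta
\]
for every prior $D$ that can be coupled with $\hat D$ so that each value changes by at most $R_{T+1}$.
\end{theorem}
\begin{proof}
Fix $i$ and $v_{-i}$. Let $W_k(v_i)=u_k(z_k(v_i))$ and $G_k=\nabla u_k(z_k(v_i))\in[0,1]^m$. By \Cref{lem:smooth}, $\norm{\nabla W_k-G_k}_\infty\le mR_0\le\delta$. Convexity of $u_k$, followed by Taylor's theorem for $z_k$, gives
\begin{align*}
W_k(v_i')&\ge W_k(v_i)+G_k\cdot\big(z_k(v_i')-z_k(v_i)\big)\\
&\ge W_k(v_i)+\nabla W_k(v_i)\cdot(v_i'-v_i)-\tfrac12m^2R_0\norm{v_i'-v_i}_2^2 .
\end{align*}
Since $m^2R_0\le\delta$, the function
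\[
U(v_i)=\frac1T\sum_{k=1}^T W_k(v_i)+\delta\sum_j\Big(v_{ij}+\frac{v_{ij}^2}{2}\Big)
\]
is convex. It also satisfies $\nabla U\ge0$ and $U(0)\ge0$. With $\kappa=1+4n\delta$, define
\[
x_i'=\nabla U(v_i)/\kappa,\qquad p_i'=\big(v_i\cdot\nabla U(v_i)-U(v_i)+U(0)\big)/\kappa .
\]
Convexity gives DSIC and $p_i'\ge0$. The utility is $(U(v_i)-U(0))/\kappa\ge0$.

By \Cref{lem:cancel}, $\nabla U$ exceeds the allocation part of $\frac1T\sum_kY_k$ by at most $4\delta$ in each coordinate. The targets of all bidders together form an average of feasible allocations. Thus $x'$ is feasible.

For revenue, let $\bar p_i(v)$ be the average of $\EE[p_i(w)]$ over the $T$ scales. Let $q_k$ be the expected price of the option chosen at $z_k+\zeta$. Then $W_k\le v_i\cdot G_k-q_k+m(2\alpha_k+R_k)$, so $v_i\cdot\nabla W_k-W_k\ge q_k-2m\delta$. By \Cref{lem:cancel}, the average of the $q_k$ is at least $\bar p_i(v)-2m\delta$. The remaining terms of $\kappa p_i'$ are nonnegative, so
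\[
\kappa p_i'(v)\ge\bar p_i(v)-4m\delta .
\]
Under $\hat D$, the expectation of $\sum_i\bar p_i$ is $\Rev(\M,\hat D)$. Each partial derivative of $\bar p_i$ is at most $8m/R_T$ in absolute value, so the coupling changes $\bar p_i$ by at most $8nm^2R_T^4\le2m\delta$. Therefore $\kappa\Rev(\M',D)\ge\Rev(\M,\hat D)-6nm\delta$. The theorem follows because $\Rev(\M',D)\le m$.
\end{proof}

\begin{corollary}\label{cor:upper}
For every $\delta\in(0,1)$ there is $\eps=2^{-2^{O(n^2m^3/\delta^2)}}$ such that $\OPT(D)\ge\Rev(\M,D)-\delta$ for every prior $D$ and every $\eps$-truthful $\M$.
\end{corollary}
\begin{proof}
Use the parameters above with $\delta/(10nm)$ in place of $\delta$. Apply \Cref{lem:round} with $\gamma=\eps=R_{T+1}/(m+1)$, and then \Cref{thm:upper}.
\end{proof}

\section{Conditions Under Which Exact Truthfulness Is Costly}\label{sec:lower}

This section proves the matching lower bound. Its notation is independent of \Cref{sec:upper}. We first record two consequences of truthfulness, then construct the instance, and finally compare the two revenues.

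\subsection{Moving Between Nearby Types}

Consider a DSIC mechanism, one bidder, and fixed bids of the others. Write her types as $v^\circ+\rho\sigma$, with $\rho>0$, and let $x(\sigma)$ be her allocation. The next lemma says that raising her value for item $j$ by $\rho h$ protects her allocation of $j$ against other changes of type. Along a row, those changes may be much larger than the raise.

\begin{lemma}\label{lem:move}
Let $h>0$, and assume that all types mentioned are in the domain.
\begin{enumerate}
\item[(i)] $x_j(\sigma'+he_j)\ge x_j(\sigma)-\norm{\sigma'-\sigma}_1/h$.
\item[(ii)] Let $l\ne j$ and $0\le \beta\le1/r$. For $c=0,\dots,r-1$, put $\sigma_c=\sigma+(c/r+\beta)e_l$ and $\sigma_c'=\sigma+(c/r)e_l+he_j$. Then
\[
\frac1r\sum_cx_j(\sigma_c')\ge\frac1r\sum_cx_j(\sigma_c)-\frac3{r^2h}-\frac2r .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ be her utility divided by $\rho$. DSIC says that $U(\sigma')\ge U(\sigma)+x(\sigma)\cdot(\sigma'-\sigma)$ for all pairs of types. Hence $U$ is $1$-Lipschitz in $\ell_1$, and $(x(\sigma')-x(\sigma))\cdot(\sigma'-\sigma)\ge0$. This monotonicity gives (i). In (ii), it gives
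\[
h\big(x_j(\sigma_c)-x_j(\sigma_c')\big)\le \beta\big(x_l(\sigma_c)-x_l(\sigma_c')\big).
\]
The incentive constraints between consecutive points of each row telescope:
\[
\sum_cx_l(\sigma_c)\le1+r\big(U(\sigma_{r-1})-U(\sigma_0)\big),\qquad
\sum_cx_l(\sigma_c')\ge r\big(U(\sigma_{r-1}')-U(\sigma_0')\big).
\]
The first sum thus exceeds the second by at most $1+2r(\beta+h)\le3+2rh$. Multiply by $\beta/(rh)$ to finish.
\end{proof}

\subsection{Names, Records and Tests}

Let $L$ be large, and let $K\in[600L,1200L]$ be prime. Put $Q_k=K^{n_k}$, where $n_1=10$ and $n_{k+1}=\lfloor3n_k/2\rfloor$. Then $Q_2=Q_1^{1.5}$ and $Q_k^{1.4}\le Q_{k+1}\le Q_k^{1.5}$.

A \emph{label} is an element of $\F_K^2$. For $\theta\in\F_K=\{0,\dots,K-1\}$, let $\pi(\theta)=(\theta,\theta^2)$. A nonzero label has at most one representation as $\pi(\theta)-\pi(\theta')$, since it determines both $\theta-\theta'$ and $\theta+\theta'$.

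\paragraph{Names.}
A \emph{symbol} of level $k$ is an integer $a\in\{1,\dots,Q_k\}$. We identify symbols with pairs in $\F_K^2\times\F_{Q_k/K^2}$, and write $y(a)$ for the first component. A \emph{name} of level $k$ is a tuple $\omega=(c,d,\theta,a)$, with integers $0\le c<Q_k^{56}$ and $0\le d<Q_k^{14}$, an element $\theta\in\F_K$, and a symbol $a$ of level $k$. We identify it with the integer
\[
\omega=cQ_k^{16}+dQ_k^2+\theta Q_k+a<Q_k^{72}.
\]
Its label is $y(\omega)=y(a)+\pi(\theta)$. Let $\Omega_k$ be the set of these names.

Since $(Q_k/K^2)^{135}\ge Q_k^{108}\ge|\Omega_{k+1}|$, we can assign to the names $\omega\in\Omega_{k+1}$ distinct polynomials $P_\omega$ over $\F_{Q_k/K^2}\supseteq\F_K$, each of degree at most $134$. The \emph{fingerprint} $H(\omega,\theta)=(y(\omega),P_\omega(\theta))$ is a symbol of level $k$. Distinct names have equal fingerprints for at most $134$ values of $\theta$.

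A random \emph{transcript} is generated backwards. Draw $\omega_{L+1}\in\Omega_{L+1}$ uniformly. For $k=L,\dots,1$, draw $c_k,d_k,\theta_k$ uniformly and independently, and set
\[
a_k=H(\omega_{k+1},\theta_k),\qquad\omega_k=(c_k,d_k,\theta_k,a_k).
\]
In particular, $y(\omega_k)=y(\omega_{k+1})+\pi(\theta_k)$.

\paragraph{Records.}
Two bidders, $A$ and $B$, each hold a \emph{record}. It consists of an optional \emph{tag} in $\Omega_1$, a \emph{line} for each $k\in[L]$, and a \emph{slot} $(k,\theta)$ for each $2\le k\le L+1$ and $\theta\in\F_K$. Each line or slot is either full or cleared, and has the following integer content and unit.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|ccc}
 & full & cleared & unit\\\hline
line $k$ of $A$ & $\omega_k$ & $c_kQ_k^{16}$ & $Q_k^{-72}$\\
line $k$ of $B$ & $\omega_k\bmod Q_k^{16}$ & $d_kQ_k^2$ & $Q_k^{-16}$\\
slot $(k,\theta)$ of $A$ & $H(\omega_k,\theta)$ & $0$ & $Q_k^{-74}$\\
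slot $(k,\theta)$ of $B$ & $H(\omega_k,\theta)$ & $0$ & $Q_k^{-18}$
\end{tabular}
\end{center}
A line is full exactly when its content is not divisible by $Q_k^2$. Its content then determines a pair $(\theta,a)$.

Initially, both records have tag $\omega_1$, only line $1$ and slot $(2,\theta_1)$ are full, and everything else is cleared. The records then change in $4L+2$ \emph{steps}, namely $(k,i)\in[L]\times[4]$ in lexicographic order, followed by $(L+1,1)$ and $(L+1,2)$. The \emph{mover} is $A$ for odd $i$ and $B$ for even $i$.
\begin{itemize}
\item In steps $(1,1)$ and $(1,2)$, the mover removes her tag and fills all her lines and slots.
\item In steps $(k,1)$ and $(k,2)$ with $k\ge2$, she clears her slots of level $k$.
\item In steps $(k,3)$ and $(k,4)$, she clears her line $k$.
\end{itemize}
The \emph{unit of step} $(k,i)$ is $Q_k^{-72}$, $Q_k^{-16}$, $Q_{k+1}^{-74}$ or $Q_{k+1}^{-18}$, for $i=1,2,3,4$ respectively.

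The initial record of $A$ depends only on $(\omega_1,c_2,\dots,c_L)$, and that of $B$ only on $(\omega_1,d_2,\dots,d_L)$. We allow initial records with all values of these parameters, along with every record that occurs later in the process. A record \emph{spells} $\omega$ at level $1$ if its tag is $\omega$. It spells $\omega$ at level $k\ge2$ if slot $(k,\theta)$ holds $H(\omega,\theta)$ for every $\theta$. The order of the steps ensures two properties of every allowed record.
\begin{enumerate}
\item[(P1)] If two slots of level $k$ are full, the record spells a name at level $k$. If it spells $\omega$ at a level $k\le L$, then line $k$ is the full line for $\omega$.
\item[(P2)] If line $k$ is full with pair $(\theta,a)$, then slot $(k+1,\theta)$ holds $a$.
\end{enumerate}

\paragraph{Tests.}
For each step $(k,i)$ and label $y$, we define a test on pairs of records. The two records need not come from the same transcript. For $k\le L$, the conditions for passing are as follows.
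\begin{itemize}
\item Test $(k,1,y)$: $B$ spells at level $k$ a name $\omega$ with label $y$, and line $k$ of $A$ is the full line for $\omega$.
\item Test $(k,2,y)$: both lines $k$ are the full lines for one name with label $y$.
\item Test $(k,3,y)$: line $k$ of $B$ is full with a pair $(\theta,a)$ satisfying $y(a)+\pi(\theta)=y$, and slot $(k+1,\theta)$ of $A$ holds $a$.
\item Test $(k,4,y)$: for some $\theta$, both slots $(k+1,\theta)$ hold the same symbol $a$, and $y(a)+\pi(\theta)=y$.
\end{itemize}
Tests $(L+1,1,y)$ and $(L+1,2,y)$ pass if both records spell, at level $L+1$, the same name with label $y$.

\begin{lemma}\label{lem:tests}
The following hold for every pair of allowed records.
\begin{enumerate}
\item[(a)] If both tags are $\omega$, then test $(1,1,y(\omega))$ passes.
\item[(b)] If test $(k,i,y)$ passes and $(k,i+1)$ is a step, then test $(k,i+1,y)$ passes.
\item[(c)] If test $(k,4,y+\pi(\theta))$ passes for at least $135$ values of $\theta$, then test $(k+1,1,y)$ passes.
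\item[(d)] Fix one bidder's record, and consider the other bidder's steps with $k\le L$. Each of their tests either always fails, or asks that one specified line or slot of the mover have a specified content. That line or slot has the unit of the step, and different tests use different ones.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) and the case $i=1$ of (b) follow from (P1), or from the definition when $k=L+1$. The other cases of (b) follow from (P2).

In (c), each record has at least two full slots of level $k+1$, so they spell names $\omega^A$ and $\omega^B$. Each passing $\theta$ has a witness $\theta'$ with $y+\pi(\theta)=y(\omega^A)+\pi(\theta')$ and $H(\omega^A,\theta')=H(\omega^B,\theta')$. As there are several such pairs, $y=y(\omega^A)$, and hence $\theta'=\theta$. The fingerprints then agree $135$ times, so $\omega^A=\omega^B$. If $k<L$, finish with (P1).

Part (d) is immediate for $i\le3$. For $i=4$, all full slots of $A$ at level $k+1$ have the same $y(a)$, so different slots correspond to different labels $y$.
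\end{proof}

\subsection{The Instance}

The bidders are $A$, $B$ and a third bidder $C$. We use a parameter $\rho\in(0,1/2)$, chosen at the end, and put $\tau=\rho Q_1^{-73}$. The number of items will be $m=L^{O(1)}$. For now, values range up to $M=10m$, and unspecified values are zero.

\paragraph{Items.}
The first group of items are called \emph{owned}.
\begin{itemize}
\item For each test there is a \emph{baton} $b(k,i,y)$, owned by the mover. The batons of step $(L+1,2)$ are \emph{final}.
\item Each of $A$ and $B$ owns one item for each of her lines and slots.
\item Bidder $A$ owns a spare item $s$. For each $\omega\in\Omega_1$, both $A$ and $B$ own an item $g_\omega$.
\end{itemize}
Next, there are two \emph{families} of items, $z_j$ and $f_j$, indexed by $j\in\{A,B\}\times\Omega_1$. Each family has size $J=2|\Omega_1|$. Finally, each of the three bidders has a \emph{prize} item, and each guard type defined below has a \emph{private} item.

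For $X\in\{A,B\}$, the \emph{default bundle} contains her prize, all items $z_{X,\omega}$ and $f_{X,\omega}$, and the other bidder's non-final batons. Let $x^\circ$ be its indicator vector.

\paragraph{Rules.}
The prior will make it costly to violate the following inequalities. In each one, $x$ is the allocation of the bidder named on the left.
\begin{align}
B:&\quad x(g_\omega)\ge1-x(f_{B,\omega}),\label{r1}\\
A:&\quad x(g_\omega)+x(b(1,1,y(\omega)))\ge1-x(f_{A,\omega}),\label{r2}\\
\text{mover of }(k,i),\ i\ge2:&\quad x(b(k,i,y))\ge1-x(b(k,i-1,y)),\label{r3}\\
A:&\quad x(b(k+1,1,y))+\tfrac{134}Kx(s)\ge1-\tfrac1K\textstyle\sum_\theta x(b(k,4,y+\pi(\theta))).\label{r4}
\end{align}
Each rule has the form $w\cdot(x-x^\circ)\ge0$ for a vector $w\in[0,1]^m$.

\paragraph{Types of $A$ and $B$.}
The base vector $v^\circ$ of bidder $X$ equals $1-\rho$ on her owned items, $M$ on her prize, and $1$ on the rest of her default bundle. She has three kinds of types.
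\begin{itemize}
\item The \emph{anchor} $\ell=2x^\circ$ has probability $1-1/M$.
\item Each of her rules $w$ has a \emph{guard}, whose values are $v^\circ-w/2$, plus $M$ for its private item. The guards share probability $1/(2M)$ equally.
\item With probability $1/(2M)$ she has a \emph{main} type, drawn as follows.
\end{itemize}
Choose uniformly one of her $2L+2$ stages: the start, or just after one of her steps. At the start, take an initial record with uniform independent parameters. Otherwise, take her record at that stage from a random transcript.

Define $\sigma\in[0,1]^m$ to be content times unit on each of her line and slot items. On each of her batons, $\sigma$ is an independent \emph{height}, uniform in $\{0,h,\dots,(K-1)h\}$, where $h$ is the unit of the step divided by $2K$. Elsewhere $\sigma=0$. Her type is $v^\circ+\rho\sigma$, except that a tag $\omega$ lowers her value for $z_{X,\omega}$ by $\tau$.

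\paragraph{Types of $C$.}
All types of $C$ value final batons at $2$ and all other owned items at $1$. There are two \emph{probes}, $t^z$ and $t^f$. Probe $t^z$ values each $z_j$ at $1/2$, probe $t^f$ values each $f_j$ at $1/2$, and both value $C$'s prize at $J+1$.

For each index $j$ there is also a guard $t_j$. It values $z_j$ and $f_j$ at $0$, the other items of both families at $1/2$, the prize at $J+2$, and its private item at $M$. The probabilities of $t^z$, $t^f$ and each $t_j$ are proportional to $1$, $\tau$ and $1+\tau$.

\paragraph{Accounting for revenue.}
Call anchors and probes \emph{roots}. Every other type $v$ sends its probability as flow $\phi(v,r)$ to roots $r$ of the same bidder. Types of $A$ and $B$ send it to the anchor. Each $t_j$ sends $\Pr[t^z]$ to $t^z$ and $\Pr[t^f]$ to $t^f$. Define virtual values by $\Phi(v)=v$ for non-roots, and
\[
\Phi(r)=r+\frac1{\Pr[r]}\sum_v\phi(v,r)(r-v)
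\]
for roots. Direct calculation gives the following.
\begin{itemize}
\item An anchor's virtual value is at least $1$ on her prize, at least $2$ on the rest of her default bundle, and at most $0$ elsewhere. On the private items of her guards it is at most $-1/(2m)$.
\item A probe's virtual value equals its value on owned items. It is $1$ on its own family and on $C$'s prize. It is at most $-1/2$ on the other family and on the private items of $C$'s guards, and $0$ elsewhere.
\end{itemize}

Fix a mechanism, a bidder, and the other bids. Let $u$ be her utility, and put $\slack(v,r)=u(v)-u(r)-(v-r)\cdot x(r)$. Substituting $p(v)=v\cdot x(v)-u(v)$ gives the identity
\begin{equation}\label{eq:dual}
\EE[p]=\EE[\Phi\cdot x]-\sum_{v,r}\phi(v,r)\big(\slack(v,r)+u(r)\big)-\sum_r\Pr[r]\,u(r).
\end{equation}
The \emph{waste} at a profile is the maximum feasible virtual welfare, minus the virtual welfare of the mechanism's allocation. Let $W^*$ be the expected maximum virtual welfare, and call $\Lambda=W^*-\Rev$ the \emph{deficit}. By~\eqref{eq:dual}, the deficit is the expected waste plus the weighted slacks and root utilities. In a truthful mechanism, all these terms are nonnegative.

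\subsection{An Almost Truthful Mechanism}

\begin{lemma}\label{lem:good}
There is a $Q_{L+1}^{-16}$-truthful, IR mechanism with $\Lambda\le\tau(3\rho m+1/Q_{L+1})$.
\end{lemma}
\begin{proof}
\emph{Allocation.} An anchor receives her default bundle. A guard of $X\in\{A,B\}$ receives her prize, her private item, and the items $z_{X,\omega}$ and $f_{X,\omega}$. However, if $C$ is a probe, the guard receives no item of that probe's family.

A main type receives her default bundle, with the following changes.
\begin{itemize}
\item If $C=t^z$, a bidder $X$ with tag $\omega$ gives up $z_{X,\omega}$.
\item If $C=t^f$, a bidder $X$ with tag $\omega$ gives up $f_{X,\omega}$ and receives $g_\omega$, with priority to $B$ when the tags coincide. A main type of $A$ also receives $s$.
\item If $C=t^f$ and both $A$ and $B$ are main, each baton whose test passes goes to its owner. Line and slot items are allocated as described next.
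\end{itemize}
In the last case, fix the opponent's type. By \Cref{lem:tests}(d), each of the bidder's tests with $k\le L$ that can pass has the form $\sigma_l=\beta$, and the items $l$ are distinct. Writing $b$ for the test's baton, define
\[
U(\sigma)=\sum_{\text{these tests}}\Big(\max\big\{\sigma_b,\tfrac12|\sigma_l-\beta|\big\}+\tfrac12(\sigma_l-\beta)\Big).
\]
This function is convex and nondecreasing, with $U(0)=0$. If a test passes, its term has a subgradient equal to $1$ on $b$ and $1/2$ on $l$. If it fails, then $|\sigma_l-\beta|$ is at least one unit and so exceeds $2\sigma_b$. The term then has a subgradient equal to $0$ on $b$, and to $0$ or $1$ on $l$. Allocate the items $l$ according to this subgradient. In all other cases, let $U=0$.

Bidder $C$ receives her prize and whatever remains of the owned items. A probe also receives what remains of its family, and a guard receives its private item. By \Cref{lem:tests}(a)--(c), the allocation of every main type satisfies her rules.

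\emph{Incentives of $A$ and $B$.} Let $p^\circ=2\norm{x^\circ}_1$. A type $v$ with allocation $x$ pays $p^\circ+v\cdot(x-x^\circ)-\rho U(\sigma)$. This is nonnegative, since $U(\sigma)\le\sigma\cdot x$ and she keeps her prize. Every type has nonnegative utility for the option $(x^\circ,p^\circ)$, and her actual utility exceeds that by $\rho U(\sigma)\ge0$. If she instead bids $v'$ and receives $x'$, the excess is
\[
(v-v')\cdot(x'-x^\circ)+\rho U(\sigma').
\]
This is zero if she is assigned the default option. It is at most $2m-M<0$ if $v'\ne v$ is a guard. It is nonpositive if $v'$ is main and $C=t^z$, because all her types value $z_{X,\omega}$ at $1-\tau$ or more. If $v'$ is main and $C=t^f$, it equals
\[
(v-v^\circ)\cdot(x'-x^\circ)+\rho\big(U(\sigma')-\sigma'\cdot x'\big).
\]
The second term is nonpositive. So is the first when $v$ is the anchor (item by item) or a guard (by its rule). When $v$ is main, the sum is $\rho(U(\sigma')+(\sigma-\sigma')\cdot x')$. On the coordinates where $\sigma$ varies, $x'$ is a subgradient of $U$ at $\sigma'$, except for at most two batons of level $L+1$. Their heights are at most $Q_{L+1}^{-16}/2$. Hence the sum is at most $\rho U(\sigma)+Q_{L+1}^{-16}$.

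\emph{Incentives of $C$.} Fix the types of $A$ and $B$. Probes pay their value, so neither gains by imitating the other. By construction, $t^z$ receives $z_j$ exactly when $t^f$ receives $f_j$. Thus $t_j$ gets the same utility, either $1/2$ or $1$, from imitating either probe. Charge $t_j$ the price that leaves her this utility. No other type wants her option, whose price includes $M$ for the private item.

\emph{Deficit.} All root utilities vanish, as do the slacks of $C$. If $C\ne t^f$, the other slacks vanish too, and the allocation maximizes virtual welfare item by item. The event $C=t^f$ has probability at most $\tau$. On it, the slacks of $A$ and $B$ total at most $2\rho m$. The waste is at most $\rho m$, plus $1$ if a final test passes. Passing requires two independent records to spell the same uniformly drawn name of level $L+1$, which has probability at most $1/Q_{L+1}$.
\end{proof}

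\subsection{Exactly Truthful Mechanisms}

Below, $P$ denotes a quantity of size $L^{O(1)}$ that may grow from line to line. It never depends on $\rho$ or on the mechanism.

\begin{lemma}\label{lem:bad}
Every DSIC and IR mechanism on the support of the prior satisfies $P\cdot(\Lambda/\tau+\rho)\ge3/4$. This holds even if negative payments are allowed.
\end{lemma}
\begin{proof}
Put $\zeta=\Lambda/\tau$. Run the steps on a single random transcript, and turn the two records into main types using independent heights.

At every time, each bidder's type has a law that is at most $P$ times her prior. At the start and at the end, the \emph{joint} law is also at most $P$ times the product prior. At the end, this holds because the records depend only on the independent vectors $(c_k)$ and $(d_k)$. At the start, it holds because
\[
\Pr[\omega_1,c_{\ge2},d_{\ge2}]\le\Pr[c_{\ge2}]\Pr[d_{\ge2}]\qquad\text{and}\qquad|\Omega_1|\le P.
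\]

\emph{Phase 1: the rules nearly hold.} Fix $X\in\{A,B\}$, the type of the other one, and $C=t^f$. Let $o$ be the guard of a rule $w$, let $j$ be its private item, and let $v$ be any main type. The incentive constraints from $o$ to $v$ and from $v$ to $\ell$ give
\[
\slack(o,\ell)\ge(o-v)\cdot\big(x(v)-x(\ell)\big).
\]
Here $o-v=-w/2+Me_j+(v^\circ-v)$, and $\norm{v^\circ-v}_1\le\rho m$. Let $\Gamma$ be the waste when $X$ bids $\ell$. The virtual values show that $|x_l(\ell)-x^\circ_l|\le\Gamma$ for each of her owned or default items $l$, and that $x_j(\ell)\le2m\Gamma$. Therefore
\[
w\cdot(x(v)-x^\circ)\ge-2\slack(o,\ell)-P\Gamma-2\rho m .
\]
The right side does not depend on $v$, and its slack and waste have weight at least $\tau/P$ in the deficit. So the largest violation of any rule, \emph{over all main types of $X$}, has expectation at most $P(\zeta+\rho)$ over the opponent's prior. The same bound, with a larger $P$, holds at every time of the process.

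\emph{Phase 2: the first baton is allocated.} Fix initial types with common tag $\omega$, and let $j=(X,\omega)$. When $C=t^z$, her virtual value for $z_j$ exceeds all others by $\tau$. So the waste is at least $\tau$ times the fraction of $z_j$ that she does not receive.

Next, expand $u(t_j)$ using each probe $r$ in turn:
\[
u(t_j)=u(r)+\slack(t_j,r)+(t_j-r)\cdot x(r).
\]
Up to $P$ times the waste at $r$, the probe receives her whole prize, nothing of the other family, and no private item of her guards. Up to the same error, the last term is therefore $1-x_{z_j}(t^z)/2$ for $r=t^z$, and $1-x_{f_j}(t^f)/2$ for $r=t^f$. Thus $|x_{z_j}(t^z)-x_{f_j}(t^f)|$ is at most $P$ times the sum of the two slacks, the two probe utilities, and the two wastes.

Averaging over the initial joint law gives $\EE[1-x_{f_j}(t^f)]\le P\zeta$. From now on, fix $C=t^f$. We have shown that $A$ and $B$ receive almost none of $f_{A,\omega_1}$ and $f_{B,\omega_1}$. They share at most one unit of $g_{\omega_1}$. Adding rules~\eqref{r1} and~\eqref{r2} shows that, initially, $A$ receives $b(1,1,y(\omega_1))$ with expected probability at least $1-P(\zeta+\rho)$.

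\emph{Phase 3: the mover keeps her baton.} We claim that step $(k,i)$ lowers the mover's expected allocation of $b=b(k,i,y(\omega_k))$ by at most $2/K$. Compare each height of $b$ before the step with the next larger height after it, keeping all other heights fixed. The unmatched height costs at most $1/K$.

If $i\le2$, the change of type, divided by $\rho$, has $\ell_1$ norm at most $KQ_k^{-73}$ for $A$ and $KQ_k^{-17}$ for $B$. For $k\ge2$, this follows from the slot units. For $k=1$, the tag contributes $Q_1^{-73}$, while the filled lines and slots contribute at most $2LQ_2^{-56}$ for $A$ and $2LQ_2^{-14}$ for $B$. By \Cref{lem:move}(i), the additional loss is at most $2K^2/Q_k\le1/K$.

If $i=3$, condition on all the independent variables that generate the transcript, except $c_k$. Earlier lines and all slots of level at most $k$ are cleared, and the tags are gone. So $c_k$ affects only line $k$ of $A$; it affects neither $B$'s type nor the baton $b$. \Cref{lem:move}(ii) applies with $r=Q_k^{56}$ and $h\ge Q_k^{-111}/(2K)$.

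If $i=4$, then $A$ has cleared line $k$, so $d_k$ affects only line $k$ of $B$. The same lemma applies with $r=Q_k^{14}$ and $h\ge Q_k^{-27}/(2K)$. In both cases, the additional loss is at most $6K/Q_k+2/r\le1/K$.

\emph{Phase 4: the next mover receives a baton.} If one bidder receives a fraction $q$ of a baton, the other receives at most $1-q$. So rule~\eqref{r3} carries our lower bound from the end of step $(k,i-1)$ to the start of step $(k,i)$, losing only the expected violation.

After step $(k,4)$, the variable $\theta_k$ is independent of the two types and $\omega_{k+1}$ taken together. Hence $B$'s expected allocation of $b(k,4,y(\omega_k))$ equals
\[
\EE\Big[\frac1K\sum_\theta x_B\big(b(k,4,y(\omega_{k+1})+\pi(\theta))\big)\Big].
\]
Rule~\eqref{r4} carries the bound to $b(k+1,1,y(\omega_{k+1}))$, with a further loss of at most $134/K$.

Altogether, at the end of the process $B$ receives final batons in expected amount at least
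\[
1-\frac{2(4L+2)+134L}{K}-P(\zeta+\rho)\ \ge\ \frac34-P(\zeta+\rho).
\]
Each unit that she receives is a unit of waste, since $C$ values final batons at $2$. The final joint law is at most $P$ times the prior, so this amount is also at most $P\zeta$.
\end{proof}

Combining the last two lemmas gives our main result.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that the following holds for all large $m$. Let $\eps=2^{-2^{m^c}}$. There are a finitely supported prior $D$, for three bidders and $m$ items, and an $\eps$-truthful, IR mechanism $\M$, such that every DSIC and IR mechanism has revenue at most $\Rev(\M,D)-4/m$. This holds even if the DSIC mechanism is defined only on the support of $D$ and may charge negative payments.
\end{theorem}
\begin{proof}
Let $m_0=L^{O(1)}$ be the number of items in the construction. Fix $P\ge1$ as in \Cref{lem:bad}, and choose $\rho=1/(12Pm_0)$. Every DSIC and IR mechanism then has deficit at least $\tau/(2P)$. For large $L$, the mechanism of \Cref{lem:good} has deficit at most $\tau/(3P)$.

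Divide all values and payments by $M$. Values now lie in $[0,1]$, the revenue gap is at least $L^{-O(1)}$, and the gain from lying is at most $Q_{L+1}^{-16}\le2^{-1.4^L}$. Take $L=\lfloor m^{2c}\rfloor$ for a small enough $c$, and add worthless items to reach $m$.
\end{proof}

\section{Extensions: Learning Exactly Truthful Auctions}

A \emph{learner} sees independent sample profiles from an unknown prior $D$, and outputs a truthful mechanism on $[0,1]^{nm}$. Let $S(n,m,\delta)$ be the least number of samples with which some learner has expected revenue at least $\OPT(D)-\delta$ for every prior $D$. The quadratic margin is used in both directions below.

\begin{theorem}\label{thm:learn}
$S(n,m,\delta)\le2^{2^{O(n^2m^3/\delta^2)}}$, and $S(3,m,1/m)\ge2^{2^{m^{\Omega(1)}}}$.
\end{theorem}
\begin{proof}
\emph{Upper bound.} Use the parameters of \Cref{sec:upper} with $\delta'=\delta/(12nm)$, and put $\gamma=R_{T+1}/m$. Round the samples down to multiples of $\gamma$. Let $\hat D$ be the product of the bidders' empirical distributions, and let $d$ be its total variation distance from the rounded prior $\tilde D$. With $S$ samples, the Cauchy--Schwarz inequality gives $\EE[d]\le n\sqrt{(1+1/\gamma)^m/S}$. This is at most $\delta'$ for $S$ of the stated size.

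Compute the best $m\gamma$-truthful mechanism for $\hat D$ by linear programming. The support of $\hat D$ lies in that of $\tilde D$, so by \Cref{lem:round} its revenue is at least $\OPT(D)-md$. Output its conversion $\M'$ from \Cref{thm:upper}.

Let $D'$ have the cell probabilities of $\hat D$, and the conditional distributions of $D$ inside the cells. \Cref{thm:upper} applies to $D'$, which is at total variation distance $d$ from $D$. Thus $\Rev(\M',D)\ge\OPT(D)-2md-10nm\delta'$, and the expected loss is at most $\delta$.

\emph{Lower bound.} Take $D$, $\M$ and $\eps$ from \Cref{thm:lower}, with $m-1$ items. Put $V=\Rev(\M,D)$, $\Delta=4/m$ and $N=\lceil\eps^{-1/4}\rceil$. For each bidder $i$, draw $N$ types $v_i^1,\dots,v_i^N$ independently from $D_i$. Define a random prior $D^*$ as follows. Bidder $i$ draws an index $j\in[N]$ uniformly, has values $v_i^j$ for the old items, and has value $j\Delta/(4N)$ for one new item.

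Distinct types under $D^*$ are at distance at least $\Delta/(4N)$. By \Cref{lem:gap,lem:extend}, we can make $\M$ truthful at the cost of a fraction $96\eps N^2/\Delta^2$ of its revenue. Hence $\EE[\OPT(D^*)]\ge V-\Delta/8$ for large $m$.

Suppose that a learner uses $S\le N\Delta/(24m)$ samples, and draw a fresh profile from $D^*$. With probability at least $1-3S/N$, no bidder's index has appeared in her samples. Condition on such indices, the samples, and the learner's coins. The values for the old items are then distributed as $D$.

Fix the bids for the new item, and subtract from each payment the bidder's value for her share of that item. This leaves a DSIC and IR mechanism for the old items, so the conditional revenue is at most $V-\Delta+\Delta/4$. The remaining event contributes at most $3Sm/N\le\Delta/8$. On average over $D^*$, the learner therefore loses at least $\Delta/2>1/m$. Finally, $N\Delta/(24m)=2^{2^{m^{\Omega(1)}}}$.
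\end{proof}

For comparison, suppose that $\delta$-truthfulness is acceptable. One can then take $\gamma=\delta/(2m)$, extend the linear program's solution by \Cref{lem:extend}, and run it on rounded bids. The same estimate of $d$ shows that $n^2(2m/\delta)^{O(m)}$ samples suffice. The second exponential in \Cref{thm:learn} is thus due to exactness alone.

\appendix

\section{Proofs missing from \Cref{sec:prelim}}\label{app:prelim}

\begin{proof}[Proof of \Cref{lem:extend}]
If all of a bidder's opponents bid in the original domain, she keeps her menu. Otherwise, her menu contains only the null option. At each new profile, give every bidder a best option from her menu. Some bid lies outside the original domain, so at most one bidder has a nontrivial menu, and the allocation is feasible. At every profile, old or new, each bidder gets an option from her menu that is within $\eps$ of the best.
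\end{proof}

\begin{proof}[Proof of \Cref{lem:round}]
Draw $v_i$, $v_i'$ and $v_{-i}$ independently from the prior, conditioned on their respective cells. Replace $v_i$ by its rounding in the utility terms of the incentive constraint from $v_i$ to $v_i'$. This changes the constraint by at most $m\gamma$. Now take expectations. The null option is treated in the same way, and averaging preserves the expected payments.
\end{proof}

\section{Proofs missing from \Cref{sec:upper}}\label{app:upper}

\begin{proof}[Proof of \Cref{lem:smooth}]
All bounds are on absolute values of partial derivatives of single coordinates. At most two translates of $b$ are nonzero at any point, and $b$ has support of length two. Hence both $Y_k$ and $F_k$ are $C^2$, with first derivatives at most $4/R_k$ and second derivatives at most $16/R_k^2$.

We use induction, starting from $h_1=0$. Suppose that the lemma holds for all $l\le k$. Then $z_l$ has first derivatives at most $2$ and second derivatives at most $1$. By the chain rule, the first and second derivatives of $E_l$ are at most
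\[
\frac{8m+4}{R_l}\le\frac{12m}{R_k}\qquad\text{and}\qquad\frac{64m^2+16}{R_l^2}+\frac{4m}{R_l}\le\frac{84m^2}{R_k^2},
\]
respectively. The same bounds hold for $\lambda_{k+1}=\frac1T\sum_{l\le k}E_l$. By the product rule, all first and second derivatives of $h_{k+1}$ are at most $138m^2/R_k^2\le R_k^{-3}$. Multiplying by $\alpha_{k+1}=R_k^4$ completes the induction.
\end{proof}

\begin{thebibliography}{DFN$^+$19}

\bibitem[BBHM05]{BBHM05} M.-F. Balcan, A. Blum, J. D. Hartline, and Y. Mansour. Mechanism design via machine learning. \emph{FOCS}, 2005.

\bibitem[BCD20]{BCD20} J. Brustle, Y. Cai, and C. Daskalakis. Multi-item mechanisms without item-independence: Learnability via robustness. \emph{EC}, 2020. arXiv:1911.02146.

\bibitem[Bla56]{Bla56} D. Blackwell. An analog of the minimax theorem for vector payoffs. \emph{Pacific Journal of Mathematics}, 6, 1956.

\bibitem[CDW16]{CDW16} Y. Cai, N. R. Devanur, and S. M. Weinberg. A duality based unified approach to Bayesian mechanism design. \emph{STOC}, 2016.

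\bibitem[CFPS21]{CFPS21} V. Conitzer, Z. Feng, D. C. Parkes, and E. Sodomka. Welfare-preserving $\eps$-BIC to BIC transformation with negligible revenue loss. arXiv:2007.09579, 2021.

\bibitem[COVZ21]{COVZ21} Y. Cai, A. Oikonomou, G. Velegkas, and M. Zhao. An efficient $\eps$-BIC to BIC transformation and its application to black-box reduction in revenue maximization. \emph{SODA}, 2021.

\bibitem[DFN$^+$19]{DFNPR19} P. D\"utting, Z. Feng, H. Narasimhan, D. C. Parkes, and S. S. Ravindranath. Optimal auctions through deep learning. \emph{ICML}, 2019.

\bibitem[DHN14]{DHN14} S. Dughmi, L. Han, and N. Nisan. Sampling and representation complexity of revenue maximization. \emph{WINE}, 2014.

\bibitem[DW12]{DW12} C. Daskalakis and S. M. Weinberg. Symmetries and optimal multi-dimensional mechanism design. \emph{EC}, 2012.

\bibitem[FKKV13]{FKKV13} A. Fiat, A. R. Karlin, E. Koutsoupias, and A. Vidali. Approaching utopia: Strong truthfulness and externality-resistant mechanisms. \emph{ITCS}, 2013. arXiv:1208.3939.

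\bibitem[GMP25]{GMP25} E. Gagushin, M. Mertzanidis, and A. Psomas. On the existence of fair allocations for goods and chores under dissimilar preferences. arXiv preprint, November 2025.

\bibitem[GW21]{GW21} Y. A. Gonczarowski and S. M. Weinberg. The sample complexity of up-to-$\eps$ multi-dimensional revenue maximization. \emph{Journal of the ACM}, 68, 2021. arXiv:1808.02458.

\bibitem[HL10]{HL10} J. D. Hartline and B. Lucier. Bayesian algorithmic mechanism design. \emph{STOC}, 2010.

\bibitem[HN25]{HN25} S. Hart and N. Nisan. The root of revenue continuity. arXiv:2507.15735, 2025.

\bibitem[LF20]{LF20} T. Lundy and H. Fu. Limitations of incentive compatibility on discrete type spaces. \emph{AAAI}, 2020.

\bibitem[NST12]{NST12} K. Nissim, R. Smorodinsky, and M. Tennenholtz. Approximately optimal mechanism design via differential privacy. \emph{ITCS}, 2012.

\bibitem[RS60]{RS60} I. S. Reed and G. Solomon. Polynomial codes over certain finite fields. \emph{Journal of the SIAM}, 8, 1960.

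\bibitem[RW15]{RW15} A. Rubinstein and S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. \emph{EC}, 2015.

\end{thebibliography}

\end{document}
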